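# TRACY–WIDOM FLUCTUATIONS FOR THE NUMBER OF INCREASING SUBSEQUENCES OF A RANDOM PERMUTATION

Claude

*Autonomous unpublished manuscript*

Let $Z_{n,k}$ count the increasing subsequences of length $k$ in a uniformly random permutation of $\{1,\ldots,n\}$, and let $Z_n=\sum_kZ_{n,k}$. Lifschitz and Pittel proved in 1981 that $n^{-1/2}\log Z_n$ converges to a constant. Pinsky showed that the law of large numbers for $Z_{n,k}$ breaks down before $k$ reaches the lengths that dominate this sum. We determine the fluctuations of the sum: those of $\log Z_n$ are of order $n^{1/6}$ and follow the GUE Tracy–Widom law. The same holds for $\sum_k\lambda^kZ_{n,k}$, for every fixed $\lambda>0$. This is the partition function of a directed polymer at fixed positive temperature, for which no exact solution is known. The proof rests on an integration by parts formula that is localized at the last meeting of two increasing subsequences.

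**1. Introduction and statement of results.** Choose a permutation uniformly from the symmetric group $S_n$, and let $L_n$ be the length of its longest increasing subsequence. Write $F_{\rm TW}$ for the GUE Tracy–Widom distribution function. Baik, Deift and Johansson [3] proved the following result.

THEOREM BDJ. $\displaystyle\lim_{n\to\infty}P\big(L_n\le 2n^{1/2}+xn^{1/6}\big)=F_{\rm TW}(x)$.

Much less is known when the subsequences are counted. Let $Z_{n,k}$ be the number of increasing subsequences of length $k$, with $Z_{n,0}=1$, and put

$$Z_n(\lambda)=\sum_{k=0}^n\lambda^kZ_{n,k},\qquad\lambda>0.$$

The total number $Z_n(1)$ was studied by Lifschitz and Pittel [17].

THEOREM LP. *The sequence $n^{-1/2}\log Z_n(1)$ converges in probability to a constant in $[2\log2,2]$.*

Pinsky [20, 21] showed that $Z_{n,k}/EZ_{n,k}\to1$ in probability when $k=o(n^{2/5})$, but not when $k/n^{4/9}\to\infty$. The lengths that matter in $Z_n(\lambda)$ are of order $n^{1/2}$, far inside the second range. Moments of $Z_{n,k}$ are studied in [15], and the dependence on $\lambda$ is explored numerically in [11]. Our result identifies the limit law.

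THEOREM 1. *For every $\lambda>0$ there are constants $f,b\in(0,\infty)$ such that, for all real $x$,*

$$\lim_{n\to\infty}P\left(\frac{\log Z_n(\lambda)-2fn^{1/2}}{bn^{1/6}}\le x\right)=F_{\rm TW}(x).$$

Since the sum has only $n+1$ terms, we obtain the following consequence.

COROLLARY 1. *The same limit holds with $\max_k\lambda^kZ_{n,k}$ in place of $Z_n(\lambda)$. Neither quantity obeys a law of large numbers under any deterministic normalization.*

REMARK. We do not evaluate $f$ and $b$ in closed form, and we do not treat $Z_{n,k}$ for a single prescribed $k$.

Theorem 1 is an instance of Kardar–Parisi–Zhang universality. As far as we know, the published Tracy–Widom limits for polymers concern either exactly solvable models, as in [1, 5], or regimes in which the disorder or the aspect ratio tends to zero, as in [2, 22]. Here $\lambda$ is fixed and arbitrary.

The proof has three parts. First, we express the variation of $\log Z$ with the endpoint through a quantity attached to the last meeting of two random subsequences. Second, we show that this quantity is asymptotically uncorrelated with everything macroscopic. It follows that every scaling limit preserves Brownian motion. Third, we deduce the Tracy–Widom law from this property.

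Several ideas have precedents. Integration by parts along two polymer paths is used for the KPZ equation in [13] and for the O'Connell–Yor polymer in [23]. Our choice of scales resembles that of [4]. The analysis near the last meeting is modeled on conditioning arguments from critical percolation [12, 16]. The exchange of thin time slabs in the last section follows the strategy of [9], and it uses a form of the generating function identity of [10].

**2. Proof of Theorem 1.** Fix $\lambda$. Constants $c,C$ may depend on $\lambda$ and on parameters that have already been fixed. Let $\|X\|_\psi$ be the least $s$ with $Ee^{|X|/s}\le2$, and let $\square_v(d)=v+[-d,d]^2$.

Let $\omega$ be a Poisson process of intensity one in the plane. For $p=(x_p,y_p)$ and $q=(x_q,y_q)$, write $p\prec q$ if $x_p<x_q$ and $y_p<y_q$. A *chain* from $p$ to $q$ is a totally ordered set $\pi$ of points of $\omega$ between $p$ and $q$. Put

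$$Z(p,q)=\sum_\pi\lambda^{|\pi|},\qquad F=\log Z,\qquad\tau(p,q)=\sqrt{(x_q-x_p)(y_q-y_p)},$$

with $Z(p,q)=0$ unless $p\prec q$. The *polymer* from $p$ to $q$ is the random chain with probabilities proportional to $\lambda^{|\pi|}$.

The model is invariant under translations and under the *boosts* $(x,y)\mapsto(e^\theta x,e^{-\theta}y)$. A half-turn exchanges the roles of the two endpoints, and we use the reversed forms of our statements without comment. By invariance, $EF(p,q)=m(\tau)$ for some function $m$. This function is superadditive, and $EZ\le e^{2\sqrt\lambda\tau}$. Hence $m(\tau)/\tau$ tends to a limit $2f\in(0,\infty)$, and

$$\mathcal E(p,q)=F(p,q)-2f\tau(p,q)$$

has nonpositive mean.

A *frame* consists of a center $v$ and two numbers $(R,S)$. With $W=2\sqrt{RS/f}$, it assigns to $p$ the coordinates

$$\xi_p=\frac{(x_p-x_v)-(y_p-y_v)}W,\qquad t_p=\frac{y_p-y_v}R.$$

We call $t$ the time, and we put $\|p\|=\max(|\xi_p|,|t_p|)$ and $B_u=\{\|p\|\le u\}$. Once a frame is chosen, points are written as $(\xi,t)$. The rescaled free energy is

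$$H(p,q)=S^{-1}\big[F(p,q)-f(x_q-x_p+y_q-y_p)\big].$$

Call a random continuous function $\mathcal H(x,s;y,t)$, $s<t$, a *landscape* if it has the following four properties. All Brownian motions have variance $2$ per unit length.

(L1) For $s<r<t$, $\mathcal H(x,s;y,t)=\max_z[\mathcal H(x,s;z,r)+\mathcal H(z,r;y,t)]$. The restrictions to disjoint time intervals are independent. The law of $\mathcal H+(y-x)^2/(t-s)$ is invariant under translations and under the shears $(x,s)\mapsto(x+as,s)$.

(L2) For every $\delta>0$ there is a random $K$ with $\|K\|_\psi\le C$ such that, for all $x,y$,
$$|\mathcal H(x,0;y,\delta)+(y-x)^2/\delta|\le K\delta^{1/3}\log^2\big(2+(|x|+|y|)\delta^{-2/3}\big).$$

(L3) Let $\delta$ be small, and let $I,I'\subset[-1/\delta,1/\delta]$ be intervals at distance at least $\delta^{0.65}$. Then the restrictions of $\mathcal H(\cdot,0;\cdot,\delta)$ to $I\times I$ and $I'\times I'$ are independent, up to an error $\exp(-\delta^{-c})$ in total variation.

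(L4) If $g$ is an independent two-sided Brownian motion, then $y\mapsto\max_x[g(x)+\mathcal H(x,0;y,\delta)]$ has the increments of a Brownian motion.

Theorem 1 follows from two propositions.

PROPOSITION 1. *There is a $b>0$ such that, in the frames $(R,bR^{1/3})$, every sequence $R\to\infty$ has a subsequence along which $H$ converges in law, locally uniformly, to a landscape.*

PROPOSITION 2. *For every landscape, $\mathcal H(0,0;0,1)$ has distribution function $F_{\rm TW}$.*

PROOF OF THEOREM 1. The propositions give the assertion for the Poisson points in $[0,n^{1/2}]^2$. Let $F_j$ be the logarithm of the weighted chain count for the first $j$ of a sequence of independent uniform points in this square. Then $F_j$ has the law of $\log Z_j(\lambda)$.

Removing a point lowers $F_j$ by $-\log(1-a)\le Ca$, where $a\le\lambda/(1+\lambda)$ is the probability that the polymer uses it. Averaging over the points gives
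$$0\le E(F_j-F_{j-1})\le CEL_j/j\le Cj^{-1/2}.$$
The number of Poisson points is $n+O(n^{1/2})$ in probability. Replacing it by $n$ therefore changes the logarithm by $O(1)$ in probability. □

It remains to prove the propositions. Sections 3–8 prove the first. Section 9, which is independent of them, proves the second.

**3. The last meeting of two chains.** Adjoin $p$ and $q$ to a chain from $p$ to $q$. Its *steps* are the open rectangles spanned by consecutive points, and it *passes* the points of its steps. It *crosses a level within $I$* if all the points that it passes on that horizontal line lie in $I$. The polymer passes a generic point $w$ with probability $a(w)=e^{-d(w)}$, where

$$d(w)=F(p,q)-F(p,w)-F(w,q)$$

is the *deficit* of $w$. Adding $w$ to $\omega$ multiplies $Z(p,q)$ by $1+\lambda a(w)$. Let $N(p,q)$ count the points of $\omega$ between $p$ and $q$. We record three elementary facts.

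(F1) The deficit is constant on each of $(N+1)^2$ rectangles. So the probability of passing some point of deficit at least $d$ is at most $(N+1)^2e^{-d}$.

(F2) The *position* of a chain at level $y$ is the abscissa of its last point below that level. Given that the position is $x$, the upper part is the polymer from $(x,y)$ to $q$, and the law of the lower part does not depend on $q$. Suppose that the level is crossed within $I$ with probability at least $1/2$, and let $w$ be the right end of $I$. Counting the possible positions shows that some point of $I$ has deficit at most $\log(2N(p,w)+2)$.

(F3) If $\omega$ is altered inside a rectangle, then every $F(p,q)$ changes by at most the sum of the old and new suprema of $|\mathcal E|$ over that rectangle. Indeed, given the part of a chain outside the rectangle, the part inside ranges over all chains of one subrectangle.

Say that $q_1$ is *left of* $q_2\ne q_1$ if $x_{q_1}\le x_{q_2}$ and $y_{q_1}\ge y_{q_2}$. A *triple* consists of two such points and a root $o\prec q_1,q_2$. We write $Z_i=Z(o,q_i)$, $F_i=\log Z_i$ and

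$$\Delta(w)=F(w,q_2)-F(w,q_1).$$

A fourth fact follows from (F2).

(F4) If the polymers from $p$ to $q_1$ and to $q_2$ each cross a level within $I$ with probability at least $1-\delta\ge1/2$, then $\inf_I\Delta-2\delta\le\Delta(p)\le\sup_I\Delta+2\delta$.

Given $\omega$, let $\pi_1,\pi_2$ be independent polymers from $o$ to $q_1,q_2$. Let $\mathbf P$ be the joint law of $(\omega,\pi_1,\pi_2)$. The points passed by both chains form an increasing sequence of rectangles. We call the last of these the *last cell*, and we denote its upper right corner by $z$. Let $w_i$ be the next point of $\pi_i\cup\{q_i\}$ after this cell. We call $\alpha=(w_1,w_2)$ the *atom*, and we write $\mu_\alpha$ for its probability given $\omega$.

Put $\nu_i(w)=\lambda Z(w,q_i)$ for $w\in\omega$, and $\nu_i(q_j)=1_{i=j}$. Thus $Z(p,q_i)=\sum_{w\succ p}\nu_i(w)$.

LEMMA 1. (a) *$\Delta$ is nondecreasing from left to right.*

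(b) *The point $w_1$ is left of $w_2$, their coordinatewise minimum is $z$, and*
$$\mu_\alpha=\frac{Z(o,z)^2}{Z_1Z_2}\big[\nu_1(w_1)\nu_2(w_2)-\nu_2(w_1)\nu_1(w_2)\big].\tag{3.1}$$

(c) *Fix $\omega$. Let $X_1,X_2$ be the positions at level $y$, and let $V$ be the total variation distance between their laws. Then*
$$P(y_z\le y)=P(X_1<X_2)-P(X_1>X_2)\in[V,2V].$$

PROOF. We use the Lindström–Gessel–Viennot exchange. Two chains with overlapping steps may swap their continuations. This preserves the product of their weights. It also preserves the set of points passed by both, which depends only on their union.

If $p_1$ is left of $p_2$, then chains from $p_1$ to $q_2$ and from $p_2$ to $q_1$ always pass a common point. Swapping at the first overlap shows that
$$Z(p_1,q_1)Z(p_2,q_2)-Z(p_1,q_2)Z(p_2,q_1)$$
is the weight of the pairs of chains from $p_i$ to $q_i$ that pass no common point. This gives (a).

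If $w_1,w_2$ were equal or comparable, or if $w_2$ were left of $w_1$, there would be a later overlap. The determinant at $(w_1,w_2)$ then gives (b), and the determinant at two positions gives the identity in (c). By (a), the difference in (c) is the total variation distance between the laws of $(X_1,X_2)$ and $(X_2,X_1)$. This lies in $[V,2V]$. □

At a point on the right or top edge of the last cell, let $a_i^\pm$ be the two one-sided limits, across that edge, of the probability that the $i$th polymer passes the point. Put

$$\Theta=\lambda^2\iint_{s,s'\ge0,\ s+s'\le1}\ \prod_{i=1}^2(1+\lambda sa_i^-+\lambda s'a_i^+)^{-1}\,ds\,ds'.$$

Let $\zeta'$ and $\zeta''$ be the integrals of $\Theta$ along the right and top edges. We call $\zeta=\zeta'+\zeta''$ the *mark*. It is comparable to the perimeter of the last cell.

The next lemma is the basic identity. A function evaluated at $F^*$ stands for an average of its values at logarithms of convex combinations of the vectors $(Z_i)$ of $\omega$ and of $\omega$ with one point added. These arguments are within $\log(1+\lambda)$ of $(F_i)$ in each coordinate. The averages that accompany $\zeta'$ and $\zeta''$ may differ.

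LEMMA 2. (a) *Let $o=0$ and $q_j=(\ell e^{\theta_j},\ell e^{-\theta_j})$, where $\theta_1<\cdots<\theta_k$. Let $\Psi$ be smooth, with derivatives of polynomial growth. Then*
$$\frac{\partial}{\partial\theta_j}E\Psi(F_1,\ldots,F_k)=-\sum_{l\ne j}\operatorname{sgn}(j-l)\,\mathbf E_{jl}\big[\partial_j\partial_l\Psi(F^*)(x_z\zeta'+y_z\zeta'')\big],$$
*where $\mathbf E_{jl}$ refers to the triple formed by $o,q_j,q_l$.*

(b) *Let $\omega$ consist of Poisson points in a rectangle $\mathsf R$ and fixed points outside it. Let $\phi$ be smooth and vanish at the coordinates of the fixed points, of the triple and of the corners of $\mathsf R$. Then, for smooth bounded $\chi$,*
$$\mathbf E\big[\chi'(F_2^*-F_1^*)(\phi(x_z)\zeta'+\phi(y_z)\zeta'')\big]\le C\|\chi\|_\infty\,\mathbf E\sum_{w\in\pi_2\cap\mathsf R}|\phi'(x_w)-\phi'(y_w)|.$$
*Here only the parts of the edges inside $\mathsf R$ are counted, and points are added only inside $\mathsf R$.*

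PROOF. Take $g=\partial_j\Psi$ in (a). Take $j=2$ and $g=\chi(F_2-F_1)$ in (b). For two configurations, let $I(\omega',\omega'')$ be the integral of $g\,dF_j$ along the straight segment joining their vectors $(Z_i)$. Put $A(v)=I(\omega,\omega+v)$.

On each horizontal line $A$ is a step function. At a jump $v$, with sides $v^-$ and $v^+$, Stokes' theorem on the triangle with vertices $\omega,\omega+v^-,\omega+v^+$ gives
$$A(v^+)-A(v^-)=I(\omega+v^-,\omega+v^+)-\sum_l\iint\partial_lg\,dF_l\wedge dF_j.\tag{3.2}$$
Parametrizing the triangle, we find $\iint dF_l\wedge dF_j=\Theta\,(a_l^-a_j^+-a_j^-a_l^+)$.

We claim that, for $l<j$, the last factor is the probability that $v$ lies on the right edge of the last cell. If the jump is caused by a point below $v$, then only $Z(o,v)$ jumps and the factor vanishes. If it is caused by a point $w$ above $v$, then the factor is
$$\frac{Z(o,v)^2}{Z_lZ_j}\sum_{w'\succ v^+}[\nu_l(w)\nu_j(w')-\nu_j(w)\nu_l(w')].$$
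The terms with $w'\succ w$ sum to zero. By the proof of (3.1), each other term is the probability that the atom is $(w,w')$ and that both preceding points are $\prec v$. This proves the claim.

Multiply (3.2) by $-\phi(x_v)$, sum over the jumps, integrate over the level and take expectations. Consider the first term on the right. For jumps caused by Poisson points, Mecke's formula gives an integral over two added points on one vertical line. The integrand changes sign when the two points are exchanged, so the integral vanishes.

The only other contribution to this term occurs in (a), at the abscissa of $q_j$. There $I=\Psi(\omega+v^+)-\Psi(\omega+v^-)$, and its integral has mean $-\partial E\Psi/\partial x_{q_j}$. Thus
$$E\int\phi'(x_v)A(v)\,dv=\phi(x_{q_j})\frac{\partial E\Psi}{\partial x_{q_j}}+\sum_l\operatorname{sgn}(j-l)\mathbf E_{jl}[\partial_lg(F^*)\phi(x_z)\zeta'],$$
where the first term on the right is absent in (b).

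The same identity holds for the ordinate, with $\zeta''$ and with the sign of the sum reversed. Subtract the two identities. The choice $\phi(x)=x$ gives (a). For (b), use $|A|\le\lambda\|\chi\|_\infty a_2$ and Mecke's formula. □

Call the atom *$\eta$-open*, where $\eta\le1$, if $\omega$ has no point in the square of side $\eta$ with upper right corner $z$. By (3.1), adding a point in this square multiplies $\mu_\alpha$ by at most $(1+\lambda)^2$. Mecke's formula gives
$$\mathbf P(\alpha\text{ is not }\eta\text{-open})\le(1+\lambda)^2\eta^2.\tag{3.3}$$

Given $\omega$ and $\alpha$, the chains before $z$ are independent polymers from $o$ to $z$. Suppose that $\alpha$ is $\eta$-open and $z\notin\square_o(1)$. Then, with probability at least $1/4$, their last points are both at distance at least $\eta$ from $z$ in the same coordinate. Hence
$$\mathbf E[\zeta\mid\omega,\alpha]\ge c\eta,\tag{3.4}$$
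even if only the parts of the edges within $\eta$ of $z$ are counted.

**4. The scale of the fluctuations.** We begin with a crude estimate.

LEMMA 3. *The function $m$ is Lipschitz, and $\|\sup_{\square_0(r)}|\mathcal E|\,\|_\psi\le Cr^{0.51}$ for $r\ge1$.*

PROOF. Removing a point lowers $F$ by at most $\log(1+\lambda)$. The sum of these decrements is at most $C$ times the length $L$ of the longest chain, and $F\ge L\log(1+\lambda)$. Differentiating in the intensity gives $\tau m'(\tau)\le Cm(\tau)$, so $m$ is Lipschitz.

The same bounds say that $F$ is a self-bounding function. The inequality of [19], applied to a binomial approximation of $\omega$, gives
$$P(|F-m(\tau)|>s)\le2e^{-cs^2/(\tau+s)}.$$
Split a square of side $2\tau$ along its antidiagonal. Then (F1) and a union bound give $m(2\tau)\le2m(\tau)+C\sqrt\tau\log\tau$ for $\tau\ge2$. Iterating, we get $2f\tau-m(\tau)\le C\sqrt\tau\log\tau$. To finish, round the endpoints to integer points, use monotonicity and take a union bound. □

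Except in the definition of $s(r)$ below, frames have $R$ large and $cR^{1/3}\le S\le R^{0.6}$, so that $S\ll W\ll R$. We have $H=-\Gamma+\mathcal E/S$, where the *cost* $\Gamma$ is given by
$$\Gamma(p,q)=\frac fS\big(\sqrt{x_q-x_p}-\sqrt{y_q-y_p}\big)^2=t\,\varphi(\xi/t)\asymp\frac{\xi^2}{t+|\xi|W/R}.\tag{4.1}$$
Here $(\xi,t)$ is the increment from $p$ to $q$. The function $\varphi$ is convex and tends to $x\mapsto x^2$ locally in $C^2$ as $R\to\infty$. In particular,
$$\Gamma(p,w)+\Gamma(w,q)-\Gamma(p,q)\ge c\|w\|\quad\text{if }p,q\in B_u,\ \|w\|\ge Cu,\ u\ge1.\tag{4.2}$$

Let $K_v$ be the least $K$ such that
$$|\mathcal E(p,q)|\le KS(1+\|p\|+\|q\|)^{3/4}\ \text{ for all }p\prec q,\qquad|\omega\cap\square_v(d)|\le Kd^3\ \text{ for all }d\ge R.$$
A point $q$ is *ahead* if $t_q\ge3$ and $|\xi_q|\le2t_q$; *behind* is defined symmetrically. The center is *inner* for a triple if $o$ is behind and $q_1,q_2$ are ahead.

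A triple as in Lemma 2(a) is *proper* if $\ell|\theta_i|\le\ell^{0.8}$, and *remote* if $\ell|\theta_i|\le\ell^{0.01}$. Its *width* is $\ell(\theta_2-\theta_1)$. Throughout, $\ell$ is large.

In the next lemma, $C_*$ denotes numbers bounded by a polynomial in $K,u,G\ge1$, and we assume that $R\ge C_*$. The word *overwhelmingly* means with polymer probability at least $1-e^{-GS}$.

LEMMA 4. *Suppose that $K_v\le K$.*

(a) *If $p,q\in B_u$, then overwhelmingly every passed point $w$ satisfies $\Gamma(p,w)+\Gamma(w,q)\le\Gamma(p,q)+C_*$.*

(b) *Let $q$ be ahead, and let $p,p'\in B_u$ have times in $[-2,2]$. Then $|H(p,q)-H(p',q)|\le C_*$. Overwhelmingly, every point $w$ with $t_w\le5/2$ passed by the polymer from $p$ to $q$ satisfies $\Gamma(p,w)\le C_*$.*

(c) *Consider a proper triple with $R\le\ell^{1/2}$. If both deficits of some point of $B_1$ are at most $S$, then each of $o,q_1,q_2$ lies in $B_{C_*}$ or is behind, respectively ahead.*

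By (4.1), the polymer in (b) moves horizontally by at most $C_*\sqrt t+o(1)$ in its first $t$ units of time. Moreover, the sides of its first step have length at most $C_*S$.

PROOF. Part (a) follows from (F1) and (4.2).

For (b), put $T_i=2^{-i}t_q$ and reveal the chain from the top. The part below time $T_i$ is a polymer from $p$ to a point at that time. Suppose that the slope $\xi/t$ of its chord is at most $4$ in absolute value. A point at time $T_{i+1}$ whose slope from $p$ differs from that of the chord by $\delta$ requires an extra cost of at least $cT_i\min(\delta^2,\delta)$. By (F1), except with probability $\exp(-GST_i^{3/4})$, the points passed at that time satisfy
$$cT_i\min(\delta^2,\delta)\le C(K+G)(T_i(1+\delta))^{3/4}.$$
So $\delta\le C(K+G)^{1/2}T_i^{-1/8}$ when $T_i$ is large. The total change of slope down to a time of order $u_0=C(K+G+u)^4\varepsilon^{-8}$ is therefore at most $\varepsilon$.

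Take $\varepsilon=1/4$ and apply (a) below that time; if $t_q\le u_0$, apply (a) directly. This proves the second assertion. By (F2), some point $w$ of bounded slope at that time has deficit $o(S)$. The inequality $H(p',q)\ge H(p',w)+H(w,q)$ now proves the first assertion. The same argument shows that, if $u=1$, $K_v\le1$, $t_q\ge u_0$ and $|\xi_q|\le\varepsilon t_q$, then
$$|H(p,q)-H(p',q)|\le C\varepsilon+C_\varepsilon K_v+o(1).\tag{4.3}$$

For (c), let $w$ be the given point and fix $q=q_i$. The chord from $o$ to $q$ has slope $O(\ell^{-0.2}R^{1/3})=o(1)$. By symmetry, assume that $|t_o|\ge|t_q|$. The above comparison of costs shows that the chord from $o$ to $w$ has slope at most $1/2$.

By the argument for (b) and by (F2), there is a point $p$, at a time of order $-\max(t_q,u_0)$, whose chord to $w$ has slope at most $3/4$ and whose deficit between $o$ and $w$ is $O(\log(KR\|p\|))$. Up to this error, $w$ has deficit at most $S$ between $p$ and $q$. One more comparison of costs shows that $q$ is ahead if $t_q\ge u_0$, and that $q\in B_{C_*}$ otherwise. □

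We draw two first conclusions, using the frames $(R,R^{0.6})$. In these frames Lemma 3 gives $K_v\le1$, except with probability $\exp(-R^c)$.

First, take $R=\ell^\gamma$ and a union bound over integer centers. Atoms with $\mu_\alpha<\ell^{-10}$ contribute $o(1)$ to $\mathbf E\zeta$. For the others, the deficits at $z$ are at most $S$, and Lemma 4(b),(c) overwhelmingly bounds the last cell by $CR$. Thus, for every $\gamma>0$,
$$\mathbf E\zeta\le C_\gamma\ell^\gamma\quad\text{for proper triples.}\tag{4.4}$$

Second, take $R=\ell$ and a remote triple. With high probability the polymers stay within $C\ell^{0.8}$ of the diagonal. For $p$ in this range at level $\ell-\ell^{0.9}$, we have $\tau(p,q_2)-\tau(p,q_1)=O(\ell^{-0.09})$. Since $m$ is Lipschitz and $\Delta$ is monotone, the oscillation of $\Delta$ over these points has mean $o(1)$. Lemma 1(c) now gives
$$z/\ell\to(1,1)\quad\text{in probability, for remote triples.}\tag{4.5}$$

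Apply Lemma 2(a) with $\Psi=(F_2-F_1)^2$. For a triple of width $a$, we obtain
$$ca\le E(F_2-F_1)^2\le Ca\sup\mathbf E\zeta.\tag{4.6}$$
The upper bound holds for proper triples, the supremum being over those with the same $\ell$. The lower bound holds for remote triples, by (3.3), (3.4) and (4.5).

Let $r\ge1$ be a power of two. Let $s(r)$ be the infimum of the numbers $s\ge r^{1/3}$ such that $\|\sup_{B_1}|\mathcal E|\,\|_\psi\le S$ in the frame $(r,S)$ for every $S>s$. By Lemma 3, $s(r)\le Cr^{0.51}$. Put $\kappa(\rho)=\max(\rho^{1/4},\rho^{0.55})$, which is submultiplicative.

A frame is *tame* if $s(r)\le S\kappa(r/R)$ for all $r$. In that case $(\rho R,\kappa(\rho)S)$ is tame too. We call $r$ *regular* if $(r,s(r))$ is tame.

LEMMA 5. *In a tame frame the following hold.*

(a) *There is a random $Y\ge0$ with $\|Y\|_\psi\le C$ such that, for all $p\prec q$, with $\rho=(1+\tau(p,q))/R$,*
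$$|\mathcal E(p,q)|\le S\max(\rho^{1/5},\rho^{3/5})\big(Y+C\log(2+\|p\|+\|q\|)\big).$$
*In particular, $\|K_v\|_\psi\le C$.*

(b) *If $1\le\beta\le\log^2R$ and $\tau(p,q)\le\beta R$, then $E\exp(c|\mathcal E(p,q)|/S)\le C^\beta$.*

PROOF. (a) A pair in $B_u$ with $\tau\asymp\rho R\ge1$ is made parallel to the diagonal by a boost whose norm, in frame coordinates, is at most $C(1+u/\rho)$. So all such pairs are covered by $(2+u/\rho)^C$ boosted and translated unit boxes of frames comparable to $(\rho R,\kappa(\rho)S)$. Take a union bound over these boxes and over dyadic $u$ and $\rho$. Pairs with $\tau<1$ are handled by enlarging them.

(b) After a boost, the pair is diagonal. Cut it into $\lceil\beta\rceil$ horizontal strips of equal height. The negative part of $\mathcal E$ is controlled by superadditivity, independence and (a).

For the positive part, let $h_j$ be the supremum of $H$ across one strip, from $\xi\in[0,1]$ to $\xi\in[j,j+1]$. By (F1), whose logarithmic terms are negligible, it suffices to show that $\sum_jEe^{ch_j}\le C$. For $|j|\le C_1R/W$, this follows from (a) and (4.1). For larger $j$, Jensen's inequality gives $Ee^{cF/S}\le e^{2c\sqrt\lambda\tau/S}$. The term $f(x_q-x_p)$ subtracted in $H$ dominates this if $C_1$ is large. □

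LEMMA 6. *For each $C_0$ there is a $c>0$ with the following property. Let $(r,S)$ be tame, where $r$ is a large power of two and $S\le C_0s(r)$. Then for some $u\in[c,1/c]$, with probability at least $c$, we have $H((0,0),(0,u))\ge c$ even when only points with $|\xi|\le1/c$ are used.*

PROOF. By Lemmas 4(a) and 5(a), we may ignore the restriction on the points. If the assertion fails, there is a sequence of such frames along which $\mathcal E^+/S\to0$ in probability for each fixed pair.

If $p'\prec p\prec q\prec q'$, then
$$H(p',q')\ge H(p',p)+H(p,q)+H(q,q').\tag{4.7}$$
Prolong or shorten any segment slightly, round its ends to a fine grid, and use Lemma 5(a) on the short pieces. We find that, on $B_u$, the suprema of $\mathcal E^+/S$ and $\mathcal E^-/S$ exceed their maxima over a fixed finite set of pairs by at most $\varepsilon(1+Y)$. Hence $\sup_{B_u}\mathcal E^+/S\to0$ in probability for every $u$.

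We claim the same for $\mathcal E^-$. If not, then along a subsequence $P(H((0,0),(0,u))<-3c)\ge c$ for some $u,c>0$. By (4.7), there are $\rho,\eta>0$ such that, with probability at least $c/2$, we have $H\le-2c$ for all pairs at times $\rho$ and $u-\rho$ with $|\xi|\le\eta$. Call this event, or any translate of it, a blockage.

For large fixed $T$, Lemma 5(a) gives $H((0,0),(0,Tu))\ge-T^{0.7}$ with probability at least $1/2$. Use (F1) to split this value at the times $iu\pm\rho$. Each piece has $H\le-\Gamma+o(1)$, so the splitting points have $|\xi|\le CT$. Let $n=\lceil C\log T\rceil$. Some run of $n$ consecutive time blocks has total value at least $-3nT^{-0.3}$. By the Cauchy–Schwarz inequality, this run stays within $\eta$ of a fixed point of $\eta\mathbb Z$. None of its $n$ blocks can then have a blockage at that point. The probability that such a run exists is at most $CT^2(1-c/2)^n<1/2$. This contradiction proves the claim.

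Apply Lemma 5(b) in the frames $(\rho r,\rho^{1/4}S)$, with $\rho$ small. It shows that, for a fixed pair, $|\mathcal E|/S$ has bounded exponential moments of every order. By the reduction to finitely many pairs, so does $\sup_{B_1}|\mathcal E|/S$. Its $\psi$-norm therefore tends to zero, and this forces $s(r)=r^{1/3}$.

Moreover, $K_v\to0$ in probability, by Lemma 5(a). Consider remote triples of width $W/4$ whose endpoints lie in $B_1$. By (4.3) and Lemma 4(b), $E(F_2-F_1)^2=o(S^2)=o(W)$. This contradicts (4.6). □

LEMMA 7. *Suppose that $\mathbf E\zeta\le C\ell^\gamma$ for all proper triples, where $0\le\gamma\le1/24$. Then $s(r_0)\le Cr_0^{1/3+\gamma}$ for all $r_0$, and there is a regular scale within a factor $Cr_0^{24\gamma}$ of $r_0$.*

PROOF. Suppose first that $s(r)/r^{1/3+\gamma}\to\infty$ along regular scales. By (4.6), a boost about one endpoint that moves the other by $O(W)$ changes $F$ by $o(S)$ in $L^2$. Two opposite boosts, one about each endpoint, compose to a translation. So the pair of Lemma 6 has the same value of $\mathcal E/S$, up to $o(1)$, as any fixed number of widely separated translates.

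The events of Lemma 6 for these translates are independent. Therefore $P(\mathcal E/S\ge c/2)\to1$. This is impossible, since $\mathcal E/S$ is uniformly integrable and has nonpositive mean. Hence $s(r)\le Cr^{1/3+\gamma}$ for regular $r$.

For general $r_0$, let $r$ maximize $s(r)/\kappa(r/r_0)$. By submultiplicativity, $r$ is regular. With $\rho=\max(r/r_0,r_0/r)$, we get
$$\rho^{1/12}s(r_0)r_0^{-1/3}\le s(r)r^{-1/3}\le C(\rho r_0)^\gamma.$$
Both assertions follow. □

**5. The configuration near the last meeting.** The point $z$ is selected by the configuration, so its surroundings could be atypical. We show that the bias is at most polynomial. For a frame centered at $v$, define the *window*
$$\Omega_k(v)=\frac{\Delta((k,1))-\Delta((-k,1))}S.$$
It depends only on the points after time $1$. Suppose that $v$ is inner, $K_v\le K$ and $k\ge k_0(K)$. Then Lemma 4(b) and (F4) give
$$\operatorname{osc}\{\Delta(w):|\xi_w|\le1,\ |t_w|\le1/2\}\le S\Omega_k+4e^{-5S}.\tag{5.1}$$

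An *$(M,\eta)$-spike* is an increasing event, determined by the points in a translate of $\{|\xi|\le\eta,\ 0\le t\le\eta\}$, on which $H(p,q)\ge M$ for a given pair in that box. Suppose that it has probability $\varrho$. By the Harris inequality and Strassen's theorem, we can *plant* it. That is, we can add new points to the box so that the result has the Poisson law conditioned on the spike. This law has density at most $1/\varrho$. Given the last new point that a polymer uses, its continuation is a polymer in the original configuration.

Call a set of centers *sparse* if any two of them differ by at least $2$ in time, or have equal times and differ by at least $3$ in $\xi$.

LEMMA 8. *Given $K$, $d$ and $k\ge k_0(K)$, there are $M,\eta,C$ with the following property. Suppose that the frame has an $(M,\eta)$-spike of probability $\varrho$, and let $e^{-S}\le\varepsilon\le1$. Then, in a sparse set, the expected number of inner centers with $K_v\le K$, with both deficits at most $dS$ and with $\Omega_k(v)\ge\varepsilon$ is at most $C\varrho^{-1}\log(2/\varepsilon)$.*

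PROOF. Consider such a center. By (5.1), one of the eight equal subintervals $I$ of $[-1,1]$ at time $0$ has $\operatorname{osc}_I\Delta\le S\Omega_k/4$. Plant a spike just below the midpoint of $I$.

By Lemma 4(b), both $F_i$ increase by at least $(M-C)S$. So the polymers use a new point, except with probability $e^{(C-M)S}$. Apply Lemma 4(b) from the last new point onward. We obtain a $d_1$, independent of $M$ and $\eta$, such that the following hold when $M$ is large and $\eta$ is small.

(i) Both deficits at the points $(\pm k,1)$ are at most $d_1S$.

(ii) Each polymer crosses time $0$ within $I$, except with probability $e^{-(d_1+5)S}$.

Call a center a funnel if $\Omega_k\ge\varepsilon$ and (i), (ii) hold for some $I\subset[-1,1]$ with $\operatorname{osc}_I\Delta\le S\Omega_k/4$. By the density bound, it suffices to show that no configuration has more than $C\log(2/\varepsilon)$ funnels.

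There is at most one funnel on each level, and (i) gives $\Omega_k\le2d_1$. Let $v$ be a funnel below a funnel $v'$. By (i) at $v$ and (ii) at $v'$, the polymers from the points $(\pm k,1)$ of $v$ cross within the interval of $v'$, except with probability $e^{-5S}$. By (F4),
$$\Omega_k(v)\le\Omega_k(v')/4+4e^{-5S}\le\Omega_k(v')/2.$$
The bound follows. □

LEMMA 9. *For every $A$ there are $A',C$ such that the following hold for all proper triples and all $L\ge2$.*

(a) *For $v\in\mathbb Z^2$, let $E_v$ be an event determined by $\omega\cap\square_v(L)$, with $P(E_v)\le L^{-A'}$. Then $\mathbf P(E_{\lfloor z\rfloor})\le CL^{-A}$.*

(b) $\mathbf P(\mu_\alpha\le e^{-L})+\mathbf P(\zeta\ge L)\le CL^{-A}$.

PROOF. By (4.4) and Lemma 7, $s(r)=r^{1/3+o(1)}$, and for each $r_0$ there is a regular scale of size $r_0^{1+o(1)}$. Let $A_0$ be a large constant. With each large regular $r$ we associate the frame
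$$R=A_0r\log r,\qquad S=A_0^{0.55}s(r)\log r.$$
Only these scales $R$ are used in this proof. Stack independent copies of the event in Lemma 6 along the diagonal. This gives a $(c\eta A_0^{0.45},\eta)$-spike of probability at least $R^{-C(A_0)}$.

*Good scales.* Let $K^\square$ be the least $K$ such that, for all $d\ge R$, the square $\square_v(d)$ has at most $Kd^3$ points and $|\mathcal E|\le KS(d/R)^{3/4}$ on it. Then $K_v\le CK^\square$. Apply Lemma 5(b) in the frames $(uA_0r,\kappa(uA_0)s(r))$, $u\ge1$, with $\beta=2\log r$. A union bound over a grid of pairs gives
$$E\exp(cK^\square\log r)\le r^C,\tag{5.2}$$
with constants independent of $A_0$ for large $r$. Call $v$ *good* at scale $R$ if $K^\square\le K$. Here $K$ is a large constant independent of $A_0$.

We claim that the probability that $v$ is good at no scale in $[R^{1/4},R^{1/2}]$ decays faster than every power of $R$. Fix $n$, and choose scales $R_1<\cdots<R_{n+1}$ in this range, with ratios at least $R^{1/(8n)}$. Let $\square_i=\square_v(\sqrt{R_iR_{i+1}})$, with $\square_0$ empty. Let $K_i$ be the statistic $K^\square$ at scale $R_i$, computed inside $\square_i$, and put $\tilde K_i=E[K_i\mid\omega\setminus\square_{i-1}]$.

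The $\tilde K_i$ are independent, and they satisfy (5.2) by Jensen's inequality. Recall that $s(r)=r^{1/3+o(1)}$. By Lemma 5(a) and (F3), $K^\square\le\tilde K_i+2$ at each scale $R_i$, $i\le n$, except on an event of superpolynomially small probability. For large $K$ we have $P(\tilde K_i>K-2)\le R^{-1/4}$. Since $n$ is arbitrary, the claim follows.

*Counting.* Put $v=\lfloor z\rfloor$. Let $R(\alpha)$ be the least scale $R\ge2L$ such that $v$ is good and $R^{1/4}\ge\log(1/\mu_\alpha)$. We claim that, for any events $E'_v$ determined by $\omega\cap\square_v(R/2)$,
$$E\,\#\{v:E'_v\text{ holds, and }R(\alpha)=R\text{ for some atom with }\lfloor z\rfloor=v\}\le R^{C_1}\sup_vP(E'_v).\tag{5.3}$$

This is clear if $R>\ell^{1/2}$. Otherwise, both deficits just below and to the left of $z$ are at most $\log(1/\mu_\alpha)\le S$. By Lemma 4(c), $v$ is inner unless it belongs to a fixed set of $CR^2$ points. For inner $v$, Lemma 4(b) bounds the deficits at $v$ by $CS$. It also places $w_1,w_2$ within $CS$ of $z$, because each is the first point of a polymer from $z$ with probability at least $\mu_\alpha$. By (3.1), $\Delta(w_2)-\Delta(w_1)\ge\mu_\alpha$. So (5.1) gives
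$$\Omega_k(v)\ge e^{-S}.\tag{5.4}$$

Now resample $\square_v(R/2)$. The window does not change. By (F3) and (5.2), with probability at least $1/2$, the new configuration has $K_v\le CK$ and deficits at most $CS$. It is also independent of $E'_v$. Choose $k$ for these constants, and then take $A_0$ so large that Lemma 8 applies. Since $\mathbb Z^2$ is a union of $CR^2$ sparse sets, (5.3) follows.

*Conclusion.* We may take $L$ large. Suppose that $R(\alpha)=R>L^5$. By minimality, there are two possibilities.

In the first, $\mu_\alpha\le\exp(-R^{1/20})$. As above, $w_1,w_2$ lie within $CR^2$ of $z$, so each $v$ carries at most $R^C$ such atoms.

In the second, $v$ is good at no scale in $[R^{1/4},R^{1/2}]$. Since $v$ is good at scale $R$, all these failures occur inside $\square_v(R/2)$.

In both cases, (5.3) shows that $\mathbf P(R(\alpha)=R)$ decays faster than every power of $R$. Part (a) follows by applying (5.3) to $E_v$ at the scales $R\le L^5$. The bound on $\mu_\alpha$ follows because $R(\alpha)\ge\log^4(1/\mu_\alpha)$. Finally, given $\alpha$, Lemma 4 bounds the last cell by $CR(\alpha)^2$, except with probability $2\exp(-L^{1/3})$. This gives the bound on $\zeta$. □

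Thus $\mathbf E\zeta\le C$, and Lemma 7 gives $s(r)\le C_0r^{1/3}$. From now on, $S=C_0R^{1/3}$. All these frames are tame, and $W\asymp R^{2/3}\asymp S^2$.

Apply Lemma 4(b) at scale $\rho R$, with a union bound over $\rho^{-C}$ centers. We see that $H$ is asymptotically equicontinuous in probability on compact subsets of $\{t_p<t_q\}$. Also, stacking the events of Lemma 6 at scale $\rho R$ gives $(c\eta\rho^{-2/3},\eta)$-spikes whose probability is bounded below uniformly in $R$.

**6. Coalescence.** Consider a triple whose root is at or before time $-1$ and whose endpoints are at or after time $1$. The *$k$-truncation* of $\omega$ is obtained by deleting:

- the points before time $-1$ whose abscissa exceeds that of $(k,-1)$;
- the points after time $1$ whose abscissa is less than that of $(-k,1)$;
- the points of the strip $|t|\le1$ outside the rectangle $\mathsf R$ with corners $(-k,-1)$ and $(k,1)$.

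Chains that stay in $|\xi|\le k$ during the strip use no deleted point. Let $\mathcal O$ be the event that $\alpha$ is $\eta$-open, $|t_z|\le1-\delta$ and $|\xi_z|\le k$.

LEMMA 10. *Let $1\le k\le R^c$.*

(a) *Suppose that $o\prec(-k,-1)$ and $(k,1)\prec q_1,q_2$. For the $k$-truncation, given the points outside the strip, $\mathbf P(\mathcal O)\le C_\delta k^C\Omega_k/\eta$.*

(b) *If $o,q_1,q_2$ lie on the boundary of the strip and have $|\xi|\le k$, then for every interval $I$,*
$$\mathbf P\big(\mathcal O,\ (F_2-F_1)/S\in I\big)\le C_\delta k^C(|I|+1/S)/\eta.$$

PROOF. Put the center at the origin. In Lemma 2(b), take $\phi\ge0$ equal to one on $[-(1-2\delta/3)R,(1-2\delta/3)R]$ and zero outside $[-(1-\delta/3)R,(1-\delta/3)R]$, with $|\phi''|\le C_\delta R^{-2}$.

In the strip, the polymer is a mixture of polymers with endpoints in $B_k$. By Lemma 4(a), the expected sum in Lemma 2(b) is at most
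$$C_\delta R^{-2}\cdot R\cdot k^CW\le C_\delta k^C/S.$$
In (a), the difference $F_2^*-F_1^*$ always lies between $\Delta((-k,1))$ and $\Delta((k,1))$. So we may take $\chi'=1$ on this range, with $\|\chi\|_\infty\le2S\Omega_k$. In (b), take $\chi$ nondecreasing, with $\chi'=1$ on the $2\log(1+\lambda)$-neighborhood of $SI$. Now use (3.4). □

LEMMA 11. *Let $o=0$, and let $q_1,q_2$ lie at level $\ell$, at distance $a$ from each other and within $k_1\ell^{2/3}$ of the diagonal. Fix $\varepsilon>0$.*

(a) *There is a $\delta>0$ such that $\mathbf P(y_z\le\delta\ell)\le\varepsilon$ for large $\ell$.*

(b) *For each $\delta>0$, $\mathbf P(y_z\le(1-\delta)\ell)\le\varepsilon$ if $a\ell^{-2/3}$ is small and $\ell$ is large.*

PROOF. By Lemma 1(a), $x\mapsto m(\sqrt{x\ell'})$ is concave. For $x\asymp\ell'\asymp\ell$, it is within $C\ell^{1/3}$ of $2f\sqrt{x\ell'}$. Hence its slope varies by at most $C\ell^{-1/3}$ on $|x-\ell'|\le C\ell^{2/3}$. Consider a horizontal interval of length $a'$, below level $(1-\delta/2)\ell$ and within $C\ell^{2/3}$ of the diagonal. Over this interval,
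$$E\operatorname{osc}\Delta\le C\min(a,a')\ell^{-1/3}.\tag{6.1}$$

Let $\ell^{0.1}\le R\le c\ell$, and put $\rho=R/\ell$. Use the frame of scale $R$ centered at $(2R,2R)$, with $k=1/\eta=\rho^{-c'}$ and $c'$ small. By Lemma 4(b), applied near the root, the polymers stay in $|\xi|\le k$ during the strip, except with probability $C\rho$. By (6.1), $E\Omega_k\le Ck\rho^{1/3}$. Lemma 10(a) and (3.3) give
$$\mathbf P(|y_z-2R|\le R/2)\le C\rho^{c'}.$$
We sum this over a geometric sequence of scales.

At level $2\ell^{0.1}$, both positions lie in $[0,\ell^{0.11}]$ with high probability. So (6.1) and Lemma 1(c) give $\mathbf P(y_z\le2\ell^{0.1})\to0$. This proves (a).

For (b), use (a) near the root. Cover the remaining levels by a single strip, and apply Lemma 10(a) and (3.3) with fixed $k$ and $\eta$. This time (6.1) gives $E\Omega_k\le Ca\ell^{-2/3}$. □

**7. The mean of the mark.** The purpose of this section is to prove the following lemma.

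LEMMA 12. *There is a $\sigma^2\in(0,\infty)$ with the following property. Consider remote triples whose widths tend to infinity. Let $\Phi(\omega)$ be uniformly bounded functions that change by $o(1)$, uniformly, when a point is added. Then $\mathbf E[\Phi(\zeta-\sigma^2)]\to0$.*

At scale $R=2^j$, fix a lattice of integer points whose mesh is about $1/10$ in both frame coordinates. Call its points *sites*, and let $v_j$ be the site nearest to $\lfloor z\rfloor$. For a site $v$ and a number $U\ge1$, let $D_v=\{|\xi|\le U,\ |t|\le1\}$.

Let $e_v(\rho)$ be the supremum of $|\mathcal E(p,q)|/(S(1+\|p\|+\|q\|)^{3/4})$ over pairs with times in $[0.9,1]$ and $t_q-t_p\le\rho$. Put
$$K_v^*=K_v^{1/2}+\sup_{1/R\le\rho\le1}\rho^{-1/10}e_v(\rho).$$
A site is *$(K,U)$-steady* if $K_v^*$, $E[K_v^*\mid\omega\setminus D_v]$ and $E[K_v^*\mid\omega\cap D_v]$ are all at most $K$.

An inner site is *$(K,U)$-eligible* if $E[K_v^*\mid\omega\setminus D_v]\le K$ and if, with positive probability given $\omega\setminus D_v$, we have $K_v\le K^2$ and some point of $B_1$ has both deficits at most $S$. Eligibility depends only on $\omega\setminus D_v$. At an eligible site, for every $K'$,
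$$K_v\le K'\quad\text{implies that both deficits at }v\text{ are at most }C(K,K',U)S.\tag{7.1}$$
To see this, compare with $H(o,(0,-2))+H((0,2),q_i)$, which does not depend on the points in $D_v$. For chains that avoid $D_v$, apply Lemma 4(b) in a configuration that witnesses eligibility. For the other chains, apply it in the present configuration.

We need three further lemmas, whose proofs we postpone. Each is uniform over proper triples.

LEMMA 13. *For each $\varepsilon>0$ there is a $K$ such that, for every $U$ and all large $J$, the average over $J/2\le j\le J$ of $\mathbf P(v_j\text{ is not }(K,U)\text{-steady})$ is at most $\varepsilon$.*

LEMMA 14. *Given $K$ and $\varepsilon$, there are $k,U$ and $\Omega_0>0$ such that, for large $j$,*
$$\mathbf P\big(v_j\text{ is inner and }(K,U)\text{-steady, and }\Omega_k(v_j)<\Omega_0\big)\le\varepsilon.$$

Write $\zeta_T=\min(\zeta,T)$. For a square $Q$ and a number $M$, put
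$$r_Q(M)=\big|\mathbf E[(\zeta_T-M)1_{z\in Q}\mid\omega\setminus Q]\big|.$$

LEMMA 15. *Given $K,k,\Omega_0,T,\varepsilon$, there are $U,C$ and numbers $\sigma_j^2$, independent of the triple, with the following property. Let $j$ be large, and take any grid of squares $Q$ of side at most $2^{j/4}$. At every $(K,U)$-eligible site with $\Omega_k(v)\ge\Omega_0$, and for every $M\in[0,T]$,*
$$|M-\sigma_j^2|\le\varepsilon+C\sum_{Q\subset D_v}E[r_Q(M)\mid\omega\setminus D_v].$$

PROOF OF LEMMA 12. Fix $T\ge1$. Take nested dyadic grids with an independent uniform offset, on which we condition throughout. Let $Q_i$ be the square of side $2^i$ that contains $z$, and put
$$M_i=\mathbf E[\zeta_T\mid Q_i,\ \omega\setminus Q_i].$$
This is a bounded reversed martingale. On $\{Q_i=Q\}$ it equals a function $M_Q$ of $\omega\setminus Q$.

Consider any two sequences of triples as in the statement. Pass to subsequences along which every $\mathbf EM_i^2$ converges. The limits decrease in $i$. So, given $\delta>0$, there is an $i_0$ such that, along both sequences,
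$$\limsup\mathbf E|M_{i_0}-M_{i_1}|\le\delta\quad\text{for every }i_1\ge i_0.\tag{7.2}$$

Given $\varepsilon$, choose the constants of Lemmas 13, 14 and 15, in that order. Then choose $\delta$ small, $i_0$ as above, and $J$ large. Apply Lemma 13 with both values of $U$. After passing to further subsequences, we find a single $j\in[J/2,J]$ for which $v_j$ is steady with probability $1-O(\varepsilon)$ along both sequences.

By (4.5), and because the widths diverge, the distance from $z$ to $o,q_1,q_2$ tends to infinity in probability. Lemmas 4(c), 9(b) and 14 show that $v_j$ is eligible and has $\Omega_k\ge\Omega_0$, with probability $1-O(\varepsilon)$. Take $i_1$ so large that $D_{v_j}\subset Q_{i_1}$ with probability $1-\varepsilon$.

For a square $Q$ of side $2^{i_0}$, let $\hat Q$ be its ancestor of side $2^{i_1}$. Then
$$\sum_QE\,r_Q(M_{\hat Q})=\mathbf E|M_{i_0}-M_{i_1}|.$$
The boxes $D_v$ overlap boundedly. Consider the eligible sites with $\Omega_k\ge\Omega_0$ whose box lies in a square $\hat Q$ with $|M_{\hat Q}-\sigma_j^2|>2\varepsilon$. By Lemma 15 and (7.2), their expected number is at most $C\delta/\varepsilon\le\varepsilon$. Hence
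$$\limsup\mathbf E|M_{i_1}-\sigma_j^2|=O(T\varepsilon).$$

By Lemma 9(a), the number of points in $Q_{i_1}$ is tight. So $\Phi(\omega)-\Phi(\omega\setminus Q_{i_1})\to0$ in probability. It follows that $\limsup|\mathbf E[\Phi(\zeta_T-\sigma_j^2)]|=O(T\varepsilon)$ along both sequences.

The case $\Phi=1$ shows that $\mathbf E\zeta_T$ has a limit that does not depend on the sequence. The assertion follows for $\zeta_T$. Now let $T\to\infty$, using Lemma 9(b). Positivity follows from (3.3) and (3.4). □

It remains to prove Lemmas 13–15.

PROOF OF LEMMA 13. Put $L=2^{20J}$ and $v_0=\lfloor z\rfloor$. By Lemmas 3 and 9(a), the following holds with probability tending to one as $J\to\infty$. The square $\square_{v_0}(d)$ has at most $d^3$ points for all $d\ge2^{J/2}$, and $|\mathcal E|\le d^{0.6}$ on it for all $d\ge L$.

Altering $D_{v_j}$ changes each $F$ by at most $C$ times the number of points involved. So the point counts, and the pairs not contained in $\square_{v_0}(L)$, contribute $O(1)$ to $K^*_{v_j}$ and to both of its conditional expectations. For the remaining pairs we first regard $v_0$ as deterministic.

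Divide $\square_{v_0}(L)$ into the layers $\frac23 2^i\le|y-y_{v_0}|<\frac43 2^i$, for $i\ge J/10$, and a central layer. Let $Y_i$ be the variable of Lemma 5(a) at scale $2^i$, for pairs inside one component of layer $i$. These variables are independent.

Work in the frame of scale $2^j$. For a pair in layer $i$ with $|t|\le u$ and $|\xi|\le d$, where $u,d\ge1$, we have $\tau^2\le C2^i(2^i+d2^{2j/3})$. Therefore
$$|\mathcal E|/S\le C(1+Y_i)2^{-|i-j|/40}u^{0.36}d^{0.35}.$$
Split a general pair at the boundaries of the layers. Use the straight line for the lower bound, and use (F1) and (4.2) for the upper bound. The pairs in $e_v(\rho)$ lie in the single layer $j$. We find that the remaining pairs contribute at most
$$C\sum_i2^{-|i-j|/40}(1+Y_i)$$
to $K^*_{v_j}$.

Let $\bar Y_i$ be the largest of $Y_i$ and its conditional expectations given $\omega\cap D_{v_j}$ or $\omega\setminus D_{v_j}$, over all $j$. The boxes $D_{v_j}$ are nested. By Doob's inequality, the $\bar Y_i$ have all moments bounded, uniformly in $U$. They are still independent.

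If $v_j$ is not steady, then $\bar Y_i>cK2^{|i-j|/80}$ for some $i$. So the number of such $j$ is at most
$$\sum_i1_{\bar Y_i>cK}\big(1+160\log_2(\bar Y_i/cK)\big).$$
Every exponential moment of a summand tends to one as $K\to\infty$. Given $A'$, the sum therefore exceeds $\varepsilon J/4$ with probability at most $L^{-A'}$ when $K$ is large. Lemma 9(a) transfers this bound to $v_0=\lfloor z\rfloor$. □

PROOF OF LEMMA 14. By (3.3) and Lemma 9(b), we may assume that $\alpha$ is $\eta$-open and $\mu_\alpha\ge\eta$, for a small fixed $\eta$. An inner steady site $v=v_j$ is then eligible. Take $k\ge k_0(4K^2)$ large. As in (5.4), $\Omega_k\ge e^{-S}$. By Lemma 4(b), we may also assume that both chains stay in $|\xi|\le k$ during the strip $|t|\le1$.

Fix $v$ and condition on $\omega\setminus D_v$. We claim that all of this has probability at most $C\Omega_k(v)$. Replace the points of the strip outside $D_v$ by independent ones, and take the $k$-truncation. By steadiness and Lemma 4(a), for large $U$ and with probability at least $1/2$, the new polymers overwhelmingly stay in $D_v$ during the strip. The new partition functions are then at most twice the old ones. The pairs of chains under consideration keep their weights. So Lemma 10(a) proves the claim.

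At an eligible site, $K_v\le4K^2$ with conditional probability at least $1/2$. By (7.1) and Lemma 8, the expected number of eligible sites with $\Omega_k\ge\max(2^{-n},e^{-S})$ is at most $Cn$. The probability in the lemma is thus at most
$$\varepsilon/2+C\sum_{n:\,2^{-n}\le\Omega_0}n2^{-n}+o(1).\qquad\square$$

PROOF OF LEMMA 15. We will plant spikes so that, inside $D_v$, the two polymers look like those of one standard triple. Condition on $\omega\setminus D_v$, and put $k'=k+1$. Let $\gamma$ be a small tolerance. In this proof, *typically* means with probability $1-O(\gamma)$.

After $\gamma$, we choose $K'$ and $U$ large, $\delta$, $\gamma'$ and $\beta$ small, $M_0$ large, $\eta$ small and $j$ large, in that order.

*Step 1: the standard triple.* Let $D^\circ=D_v\cap\{|t|\le1-\eta\}$. Let $\hat\omega$ agree with $\omega$ on $D^\circ$ and consist of independent Poisson points elsewhere. Typically, both configurations have $K_v\le K'$. By Lemma 4(a), polymers in the strip $|t|\le1-\eta$ with endpoints in $B_{k'+1}$ then overwhelmingly stay in $D^\circ$. So their laws and free energies agree in $\omega$ and $\hat\omega$, up to $o(1)$.

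The standard triple, in $\hat\omega$, has root $p=(-\beta,-1+\eta)$ and endpoints $q^\pm=(\pm k'+\beta,1-\eta)$. For this triple, put
$$\sigma_j^2=\mathbf E\zeta_T,\qquad X=H(p,q^+)-H(p,q^-),\qquad\Lambda(x)=\mathbf E[(\zeta_T-M)1_{X<x}].$$
By Lemmas 4(a) and 11(a), its last cell typically lies in $\{|\xi|\le U/2,\ |t|\le1-2\delta\}$. By Lemma 10(b) and (3.3),
$$\sup_xP(|X-x|\le2\gamma')=O(\gamma).\tag{7.3}$$

Let $q$ be either endpoint. Move $p$ to the right by at most $2\beta$, to $p'$, and move $q$ to the left by at most $2\beta$, to $q'$. We claim that typically, for all such choices, the law of the part of the polymer in $|t|<1-\delta$ changes by $O(\gamma)$ in total variation.

When only one end moves, this follows from Lemmas 11(b) and 1(c). The bound is uniform, since the difference in Lemma 1(c) is monotone in the moving end. When both ends move, the density of the new law is the product of the two single densities and the factor
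$$\frac{Z(p',q)Z(p,q')}{Z(p',q')Z(p,q)}.$$
Here we ignore the negligible event that the middle part is empty. The factor is at least one by Lemma 1(a), and the claim follows.

*Step 2: two adjustable spikes.* In the layer $1-\eta\le t\le1$, place a column of boxes along each of the lines $\xi=\pm k'$. Each box supports an event of Lemma 6 at scale $\rho R$, where $\rho\asymp(\eta/M_0)^{3/2}$. We choose $\rho$ so that planting a whole column gives a spike of height $2M_0$. Each column has at most $\eta^{-0.6}$ boxes. Call a configuration in which some of the boxes have been planted a hybrid.

Consider the horizontal strips occupied by the boxes. Before planting, the bound on $E[K_v^*\mid\omega\setminus D_v]$ shows that
$$|\mathcal E(w,w')|\le\eta^{0.05}S(1+\|w\|+\|w'\|)^{3/4}\quad\text{within every strip,}\tag{7.4}$$
with probability tending to one as $\eta\to0$. The strips are conditionally independent, so the sum of their failure probabilities tends to zero. Planting changes the law of each strip by a bounded density. So typically (7.4) holds in all hybrids.

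In a hybrid, start a polymer to $q_i$ at time $1-\eta$, with $|\xi|\le k'+1$. We claim that it overwhelmingly moves by at most $2\eta^{0.1}$ during the layer. Indeed, moving by $\eta^{0.1}$ before its last new point costs $c\eta^{-0.8}$, while (7.4) allows a total gain of $C\eta^{-0.6}$. For long excursions, the cost grows at least linearly and the gain sublinearly. After the last new point, Lemma 4(b) applies.

For a hybrid, define
$$g_i^\pm=\max_{|\xi\mp k'|\le\beta}H((\xi,1-\eta),q_i)-H((0,1),q_i),\qquad x_i=g_i^--g_i^+.$$
Before planting, these numbers are bounded by Lemma 4(b). The confinement just proved has three consequences.

- By (7.4), planting one box raises the value on its own side by at most $C\eta^{0.05}$.
- Planting affects the value on the other side by $o(1)$.
- By (F4), $g_2^\pm-g_1^\pm$ stays bounded, and $x_1-x_2\ge\Omega_0-o(1)$.

Fix a target $x$ in a bounded range. Plant left boxes one at a time until $g_1^-\ge M_0$. Then plant right boxes until $g_1^+\ge M_0-x$. Typically this yields
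$$|x_1-x|\le\gamma',\qquad x_2\le x-\Omega_0/2.\tag{7.5}$$
Also plant an $(M_0,\eta)$-spike at $\xi=0$ in the layer $-1\le t\le-1+\eta$. Call the resulting configuration $\omega'$.

The construction does not look at $D^\circ$, and it selects among boundedly many hybrids. So $\omega'\setminus D^\circ$ is independent of $\hat\omega$. Its law has bounded density with respect to the conditional law of $\omega\setminus D^\circ$.

*Step 3: the polymers in $\omega'$.* Add the bottom spike first. By (7.1) and Lemma 4(b), the polymers from $o$ to $q_i$, or to a point of the top layer with $|\xi|\le k'+1$, overwhelmingly use a new point. So they cross time $-1+\eta$ within $[-\beta,\beta]$. As in Lemma 8(i), the deficits of those points of the top layer remain bounded independently of $M_0$.

The top spikes therefore raise each $F_i$ by $(M_0-C)S$. So each polymer overwhelmingly uses a new top point. By Lemma 4, applied between its last new bottom point and its first new top point, it crosses time $1-\eta$ within $\beta$ of $-k'$ or of $k'$.

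Consider the logarithm of the ratio of the weights of the right and left routes for the $i$th polymer. By equicontinuity of $H$ in $\hat\omega$, it is typically within $\gamma'S$ of $(X-x_i)S$. In view of (7.3), there are typically two cases.

If $x_2<X<x_1$, then the first polymer goes left and the second goes right. By Step 1, their middle parts are $O(\gamma)$-close in law to the standard ones. By Lemma 1(c), they too meet after time $1-\delta$ only with probability $O(\gamma)$. So the last cells can be coupled to agree, except with probability $O(\gamma)$. Since $\Theta$ is Lipschitz in the passage probabilities and bounded below, the truncated marks then differ by $O(T\gamma)$.

If $X\notin[x_2,x_1]$, then both polymers take the same side. By Step 1 and Lemma 1(c), $t_z\le1-\delta$ only with probability $O(\gamma)$.

Let $D'$ be the union of the squares $Q$ contained in $D_v\cap\{|t|\le1-\delta\}$. We have shown that $\mathbf E[(\zeta_T-M)1_{z\in D'}\mid\omega\setminus D^\circ]$, evaluated at $\omega'$, is within $O(T\gamma)$ of $\Lambda(x_1)-\Lambda(x_2)$ in $L^1$.

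Let $\Sigma$ be the sum in the statement. By the density bound, (7.3) and (7.5), for each target $x$ there is an $x'\le x-\Omega_0/2$ with
$$|\Lambda(x)-\Lambda(x')|\le O(T\gamma)+C\Sigma.$$
Choose $C_1$, independently of $\gamma$, so that $P(|X|\ge C_1)\le\varepsilon/(4T)$. Start from $x=C_1$ and iterate. We pass $-C_1$ within $4C_1/\Omega_0+1$ steps. Since $\Lambda(\infty)-\Lambda(-\infty)=\sigma_j^2-M$, the lemma follows when $\gamma$ is small. □

**8. Proof of Proposition 1.** Put $b=(4\sigma^4/f)^{1/3}$ and $S=bR^{1/3}$, so that $S^2=\sigma^2W$. This changes the previous frames only by constant factors. By Lemma 5(a) and equicontinuity, subsequential limits $\mathcal H$ exist and are continuous.

The composition rule follows from (F1) and Lemma 4(a). Independence and translation invariance are inherited from $\omega$. Boosts with $\theta=aW/(2R)$ converge to shears, and they preserve the law of $\mathcal E$. This gives (L1). Lemma 5(a) at scale $\delta R$ gives (L2).

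For (L3), note that a deviation of $\delta^{0.65}/3$ from a chord of duration $\delta$ costs at least $c\delta^{0.3}$. By Lemma 5(a), the errors are at most $\delta^{0.32}$ in the relevant range, except with probability $\exp(-\delta^{-c})$. On this event, the polymers with endpoints in $I$ and those with endpoints in $I'$ overwhelmingly use points from two fixed disjoint regions. The resulting bound in total variation passes to the limit.

For (L4), take $\ell=R^{100}$ and center the frame at $(\ell,\ell)$. Given $\xi_1<\cdots<\xi_k$, put $\theta_j=\xi_jW/(2\ell)$. The point $q_j$ of Lemma 2(a) then has frame coordinates $(\xi_j,0)+o(1)$. Let $\sum_ju_j=0$ and $\Psi=\exp(i\sum_ju_jF_j/S)$. By Lemmas 2(a), 9(b) and 12, together with (4.5),
$$\frac\partial{\partial\xi_j}E\Psi=u_j\sum_l\operatorname{sgn}(j-l)u_l\,E\Psi+o(1),$$
and these derivatives are bounded. Integrating along the dilations of $(\xi_j)$ gives
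$$E\Psi\to\exp\Big(\sum_{j<l}u_ju_l|\xi_j-\xi_l|\Big).$$
This is the characteristic function of the increments of Brownian motion with variance $2$.

By Lemma 4(b) at small scales, $H(0,\cdot)$ is equicontinuous near the center. Hence its increments at time $0$ converge to those of Brownian motion. The same holds at time $\delta$. The first profile is independent of the points after time $0$. By (F2) and Lemma 4(b), the two profiles are related in the limit by the formula in (L4). This proves (L4). □

**9. Proof of Proposition 2.** We compare $\mathcal H$ with an independent directed landscape $\mathcal L$. This is a landscape in our sense. Properties (L1) and (L2) are proved in [8]. Property (L3) follows from the quantitative independence estimates of [6, Section 3.1] and [14, Theorem 3.4]. Property (L4) is the Brownian invariance of the KPZ fixed point [18].

Moreover, $\mathcal L(0,0;x,s)$ has the law of $s^{1/3}\mathcal A_1(s^{-2/3}x)$ as a process in $x$. Here $\mathcal A_1>\mathcal A_2>\cdots$ is the parabolic Airy line ensemble. The ensemble $\mathcal A_i(x)+x^2$ is stationary, each of its values has exponential tails, and $\mathcal A_1(0)$ has distribution function $F_{\rm TW}$. We use the following result of Dauvergne [7].

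THEOREM D. *Fix $k$ and an interval of length $T\ge1$. There is an ensemble of continuous curves whose top $k$ curves on this interval, given all other values, are independent Brownian bridges. Its curves are strictly ordered with probability at least $e^{-C_kT^3}$. Conditioned on this event, it has the law of $\mathcal A$.*

Let $\delta$ be small, and put $a_0=\delta^{0.65}$, $a=\delta^{0.64}$ and $\eta=\delta^{0.3}$. Call a quantity *negligible* if it is $O(\exp(-\delta^{-c}))$. For a function $g$, define
$$\tilde g(y)=\max_{|x-y|\le a_0/3}[g(x)+\mathcal H(x,0;y,\delta)].$$
Suppose that $g$ is a Brownian motion with drift at most $2a_0^{-1/2}$ in absolute value. By (L2), the restriction on $x$ then has no effect for $|y|\le1/\delta$, except with negligible probability. We postpone the proof of the following lemma.

LEMMA 16. *Let $g$ be a Brownian motion, and let $u\le v$ lie in $[-\delta^{-1/2},\delta^{-1/2}]$. The joint law of*
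$$\tilde g(u)-g(u-a),\qquad(\tilde g(y)-\tilde g(u))_{u\le y\le v},\qquad g(v+a)-\tilde g(v)$$
*is the same for $\mathcal H$ and for $\mathcal L$, up to a negligible error in total variation.*

PROOF OF PROPOSITION 2. Let $X_s$ be the value from $(0,0)$ to $(0,1)$ obtained by composing $\mathcal L$ on $[0,s]$ with $\mathcal H$ on $[s,1]$. By (L2) and continuity, $X_s\to X_0$ in probability as $s\to0$. So it suffices to show that, for each $s_0>0$ and each bounded interval $J$,
$$\int_J|P(X_s\le x)-P(X_{s+\delta}\le x)|\,dx=o(\delta),\tag{9.1}$$
uniformly in $s_0\le s\le1-\delta$.

Put $g=\mathcal L(0,0;\cdot,s)$, and let $\phi$ be the second curve of the corresponding rescaled ensemble. Put $h=\mathcal H(\cdot,s+\delta;0,1)$. If $s+\delta=1$, let $h$ be $0$ at the origin and $-\infty$ elsewhere.

Let $T=\delta^{-\gamma}$, with $\gamma>0$ small, and let $I=[-T+3,T-3]$. By (L2) and Theorem D, except with probability $o(\delta)$, both variables in (9.1) equal $\max_I(h+\tilde g)$. For one of them $\tilde g$ is computed from $\mathcal H$, and for the other from $\mathcal L$.

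With the same exception, the following hold on $[-T,T]$:

- $|g|\le T^3$;
- $g$ and $\phi$ oscillate by at most $\eta/20$ on intervals of length $2a$;
- $|\tilde g-g|\le\eta/20$.

We condition on $h$ and $\phi$, and we split the range of $x$ at $\max_I(h+\phi)+4\eta$.

*Small $x$.* The contribution to (9.1) is at most
$$5\eta\,P\big(\max_I(h+g)\le\max_I(h+\phi)+5\eta\big)+o(\delta).$$
On this event, $g-\phi\le10\eta$ at a maximizer of $h+(g+\phi)/2$.

Cover $I$ by unit intervals, and consider the maximizer within each. Apply Theorem D, with $k=2$, to the concentric interval of length $3$. The sum and difference of the two bridges are independent, so the maximizer is independent of the difference. By the reflection principle, a bridge with endpoints in $[0,T]$ stays positive and is at most $10\eta$ at a given point of the middle third with probability at most $CT^2\eta^3$. Larger endpoint gaps have total probability $o(\delta)$. So the contribution is at most $CT^3\eta^4+o(\delta)=o(\delta)$.

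*Large $x$.* Apply Theorem D, with $k=1$, on $[-T,T]$. At the price of a factor $\exp(T^C)$, we may take $g$ to be a Brownian motion started from a given value at $-T$, weighted by a bounded function of $g(T-1)$. We must compare, for the two landscapes, the weighted probabilities of
$$\{g>\phi\text{ on }[-T,T-1]\}\cap\{h+\tilde g\le x\text{ on }I\}.\tag{9.2}$$
Here $x-h\ge\phi+4\eta$ on $I$. If $\gamma$ is small, it suffices to show that the difference is negligible.

We scan from left to right, observing only one of $g$ and $\tilde g$ at a time.

1. Observe $g$ until the first point $u\in a\mathbb Z\cap[-T+2,T-2]$ with $g(u)\ge\phi(u)+3\eta$.
2. Observe $\tilde g$ from $u+a$ until the first grid point $v\ge u+a$ with $\tilde g(v)\le\phi(v)+2\eta$ or $v\ge T-2$.
3. Resume observing $g$ at $v+a$, and repeat until $T-1$ is reached.

Assume the oscillation bounds above, which fail with negligible probability. Wherever $g$ is not observed, we have $g>\phi$. Wherever $\tilde g$ is not observed in $I$, we have $\tilde g\le\phi+4\eta$. So the observations determine the event (9.2).

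For fixed $u$ and $v$, Lemma 16 shows that the observed increments from $u$ to $v+a$ have the same law for both landscapes, up to a negligible error. By (L3), they are also independent of the later increments, up to a negligible error. Now use backward induction on the grid point at which we resume observing $g$. The events specifying the next pair $(u,v)$ are disjoint and polynomially many in $1/\delta$. So the errors add, and their total is negligible. This proves (9.1). □

It remains to prove Lemma 16.

PROOF OF LEMMA 16. We first use the shorter gap $a_0$. Put
$$B=\tilde g(u)-g(u-a_0),\qquad A=g(v+a_0)-\tilde g(v),$$
and let $G$ be the process of increments in the statement. Let $\hat A,\hat B$ be the characteristic functions of $A,B$; they do not depend on $u,v$. We consider frequencies $|p|,|q|\le p_0=\delta^{-0.322}$. Since $E|A|+E|B|\le Ca_0^{1/2}$, both functions are $1+o(1)$ at these frequencies. Write $\approx$ for equality up to a negligible error, in total variation when the terms are measures.

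By (L3), the variables
$$A'=g(u-a_0)-\tilde g(u-2a_0),\qquad B'=\tilde g(v+2a_0)-g(v+a_0)$$
are independent of each other and of $(B,G,A)$, up to a negligible error. They have the laws of $A$ and $B$. On the other hand, $A'+B$, $G$ and $A+B'$ are increments of $\tilde g$ over adjacent intervals. Let $\mathbb W$ be Wiener measure. By (L4),
$$\hat A(p)\hat B(q)\,E[e^{ipB+iqA};G\in\cdot\,]\approx e^{-2a_0(p^2+q^2)}\,\mathbb W.$$
Taking $q=0$ gives $\hat A(p)\hat B(p)\approx e^{-2a_0p^2}$. Hence
$$E[e^{ipB+iqA};G\in\cdot\,]\approx\hat B(p)\hat A(q)\,\mathbb W.\tag{9.3}$$

Next we compute $\hat B$. Let $g(0)=0$. By (L1) and (L4), $E\max_x[g(x)+\mathcal H(x,0;0,t)]$ is additive in $t$. By (L2) it is $O(t^{1/3})$, so it vanishes. By shear invariance, adding a drift $2w$ to $g$ changes this mean to $tw^2$.

Take $u=v=0$, so that $A+B=g(a_0)-g(-a_0)$. For real $|w|\le a_0^{-1/2}$, the Cameron–Martin formula gives
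$$e^{-2a_0w^2}E[Be^{w(A+B)}]\approx\delta w^2+2a_0w.$$
Both sides are analytic and uniformly bounded on the complex disc of radius $a_0^{-1/2}$. By the two-constants theorem, the approximation persists on the disc of half that radius. In particular, it holds at $w=ip$.

The errors in (9.3) come from total variation bounds for variables with bounded second moments, so we may differentiate it in $p$. At $q=p$, we obtain $\hat B'(p)/\hat B(p)\approx-2a_0p-i\delta p^2$. Thus
$$\hat B(p)\approx e^{-a_0p^2-i\delta p^3/3},\qquad\hat A(p)\approx e^{-a_0p^2+i\delta p^3/3}.$$
So the right-hand side of (9.3) is the same for both landscapes, up to a negligible error.

Finally, widening the gaps from $a_0$ to $a$ adds independent Gaussian variables to $B$ and $A$. This multiplies the transform in (9.3) by $e^{-(a-a_0)(p^2+q^2)}$. Since $ap_0^2=\delta^{-0.004}$, the frequencies beyond $p_0$ contribute a negligible amount. By Fourier inversion, the two measure-valued densities of the real coordinates differ by a uniformly negligible amount. These coordinates lie in $[-1,1]$, except with negligible probability. Integrating over that range completes the proof. □
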